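Claude

*Autonomous unpublished manuscript*

*Géométrie algébrique / Algebraic geometry*

# A Quaternionic Hyperbolic Period Map for Moduli of Cubic Surfaces

**Abstract.** Allcock, Carlson and Toledo proved that the moduli space of stable cubic surfaces, branched to order six along the discriminant, is a quotient of complex hyperbolic four-space. We show that if it is branched to order five instead, it has a Legendrian immersion into the twistor space of a compact arithmetic quotient of quaternionic hyperbolic four-space. The monodromy is Zariski dense in $Sp(4,1)$. Thus a closed quaternionic hyperbolic manifold can receive, from a projective manifold, a harmonic map of the largest possible rank with Zariski dense monodromy.

**Une application des périodes hyperbolique quaternionienne pour les surfaces cubiques**

**Résumé.** Ramifié à l'ordre cinq le long du discriminant, l'espace des modules des surfaces cubiques stables admet une immersion legendrienne dans l'espace des twisteurs d'un quotient arithmétique compact de l'espace hyperbolique quaternionien de dimension quatre. La monodromie est Zariski dense dans $Sp(4,1)$.

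## 1. Main results

Let $M_\ell$ be the moduli orbifold of stable cubic surfaces, branched to order $\ell$ along the discriminant, and let $G_\ell$ be its fundamental group. By [1] and [2], the universal cover $\widetilde M_6$ is the unit ball in $\mathbb C^4$. Allcock, Basak and Looijenga [3] ask whether $\widetilde M_\ell$ has a special interpretation for $\ell=3,4,5$. We give one for $\ell=5$. Let $Z$ be the twistor space of quaternionic hyperbolic four-space, a complex contact manifold of dimension nine.

**Theorem.** *There are a cocompact arithmetic lattice $\Gamma\subset Sp(4,1)$, a homomorphism $\rho:G_5\to\Gamma$ with Zariski dense image, and a $\rho$-equivariant holomorphic Legendrian immersion*
$$F:\widetilde M_5\longrightarrow Z .$$
*The induced map $M_5\to\Gamma\backslash Z$ extends to a finite holomorphic map on the geometric invariant theory compactification.*

This has consequences for the moduli space and for the geometry of quaternionic hyperbolic manifolds.

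**Corollaries.**

(1) *The space $\widetilde M_5$ is a manifold. It has a $G_5$-invariant Kähler metric for which it admits a minimal isometric immersion into quaternionic hyperbolic four-space. The group $G_5$ is infinite.*

(2) *There are a closed quaternionic hyperbolic manifold $N$ of real dimension $16$, a smooth projective fourfold $Y$, and a harmonic map $f:Y\to N$ of rank $8$, such that $f_*\pi_1(Y)$ is Zariski dense and $f_*[Y]\neq0$ in $H_8(N,\mathbb Q)$.*

(3) *The twistor space of $N$ contains an irreducible compact horizontal subvariety of the maximal dimension, four, whose normalization has Zariski dense monodromy.*

**Remarks.** (1) Carlson and Toledo [6] showed that a harmonic map from a compact Kähler manifold to a quaternionic hyperbolic $n$-manifold has rank at most $2n$, and that it comes from a variation of Hodge structure if its rank exceeds two. The standard examples of rank greater than two lie in totally geodesic ball quotients. We know of no earlier one with Zariski dense monodromy. Non-geodesic variations of maximal dimension for an orthogonal group, over a noncompact base, were found in [7].

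(2) We do not determine the kernel of $\rho$, nor whether its image has finite index in $\Gamma$. So the theorem falls short of deciding whether a cocompact lattice in $Sp(n,1)$ can be a Kähler group.

(3) Our construction rests on the presentation in [3]. The representation factors through a Hecke algebra of type $E_6$, and the braid relation is checked by the Temperley–Lieb mechanism of Jones [13]. Deroin and Marché [10] earlier used characteristic classes to obtain complex hyperbolic structures from representations at fifth roots of unity, in their case on moduli spaces of curves.

We now define the spaces in the theorem. Let $M_1$ be the orbifold quotient by $PGL_4$ of the stable locus in the space $\mathbb P^{19}$ of cubic surfaces. Its generic stabilizer is trivial. The ring of invariants has generators of degrees $8,16,24,32,40,100$, and the discriminant has degree $32$. The compactification $\overline M$ is the weighted projective space $\mathbb P(1,2,3,4,5)$, and it adds a single point, the cusp, to the coarse space of $M_1$; see [11, §9.4].

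The nodal surfaces form an irreducible normal crossing divisor $D_1\subset M_1$. Extracting an $\ell$-th root of the equation of each local branch gives $M_\ell$, with its normal crossing divisor $D_\ell$. Put $G=\pi_1^{orb}(M_1-D_1)$, and call a small loop around $D_1$ a *meridian*. Then $G_\ell$ is the quotient of $G$ by the $\ell$-th powers of the meridians.

For the target, let $V=\mathbb H^5$, with scalars acting on the right, and let $h$ be a quaternionic hermitian form of signature $(4,1)$. Its isometry group is $Sp(4,1)$. Quaternionic hyperbolic space $B$ is the set of negative quaternionic lines in $V$. The twistor space $Z\subset\mathbb P^9$ is the set of negative *complex* lines, and it fibers over $B$ with fiber $\mathbb P^1$.

Write $h=h_0+j\omega$, where $h_0$ is complex hermitian and $\omega$ is complex symplectic. A holomorphic map to $Z$, given locally by a vector $v$, is *horizontal* if $\omega(v,dv)=0$. A horizontal immersion of a fourfold is called *Legendrian*.

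## 2. Construction of the monodromy

The vertices of the Petersen graph are the two-element subsets of $\{1,\dots,5\}$, and two are joined when they are disjoint. Its Artin group $A$ has generators $\sigma_{ab}$, which braid if they are joined and commute otherwise. The main theorem of [3] states that $G$ is the quotient of $A\rtimes S_5$ by the relation
$$\gamma\,\sigma_{45}=\sigma_{15}\sigma_{24}\sigma_{35}\sigma_{14}\sigma_{25},\qquad \gamma=(123)(45),$$
and that the $\sigma_{ab}$ are meridians. Each factor on the right is the conjugate by $\gamma$ of the one before it. Since $\gamma^6=1$ and $\gamma$ commutes with $\sigma_{45}$, the relation is equivalent to
$$(\sigma_{15}\gamma)^5=\sigma_{45}.\tag{1}$$

Let $\zeta$ be a complex number of modulus one such that
$$d=|\zeta-\bar\zeta|^2=2-\zeta^2-\bar\zeta^2$$
satisfies $1\le d<2$, and put $c=\sqrt{d-1}$. On $V$, with basis $e_0,\dots,e_4$, take
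$$h(x,y)=(d-2)\,\bar x_0y_0+\bar x_1y_1+\dots+\bar x_4y_4 .$$
The vector $r=(1,1,1,1,cj)$ has norm $2d$, and the reflection in it is
$$s(x)=x-r\,h(r,x)/d .$$
It is orthogonal to $e_1-e_2$ and $e_2-e_3$, and $|h(r,e_3-e_4)|^2=d$. The reflections in these four vectors therefore satisfy the Coxeter relations of type $A_4$. This gives an action $p\mapsto[p]$ of $S_5$ on $V$, in which $S_4$ permutes $e_1,\dots,e_4$ and $[(45)]=s$.

For $1\le k\le4$, let $T_k$ be the diagonal matrix whose entry in position $k$ is $\bar\zeta$ and whose other four entries are $\zeta$.

**Proposition 1.** *There is a homomorphism $\rho_\zeta:G\to Sp(4,1)$ with $\rho_\zeta(\sigma_{k5})=T_k$ and $\rho_\zeta(p)=\mathrm{sgn}(p)[p]$ for $p\in S_5$.*

*Proof.* We have $T_4r=r\zeta$, so $T_4$ commutes with $s$. It also commutes with $S_3$. We may therefore define the images of all the $\sigma_{ab}$ by conjugating $T_4$. The group $S_5$ is transitive on joined pairs of vertices and on unjoined pairs, and the $T_k$ commute. It remains to check one braid relation, and (1).

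Both involve only elements commuting with $T_4$. Such elements are determined by their action on the complex space $\{x:T_4x=x\zeta\}$, which has the basis
$$f_0=e_0,\ \dots,\ f_3=e_3,\quad f_4=e_4j .$$
In this basis $r=(1,1,1,1,c)$, the map $T_4$ is the scalar $\zeta$, and
$$T_1=\mathrm{diag}(\zeta,\bar\zeta,\zeta,\zeta,\bar\zeta)=\zeta+aP .$$
Here $a=\bar\zeta-\zeta$, and $P$ is the orthogonal projection onto $\langle f_1,f_4\rangle$.

The image of $\sigma_{24}=\gamma\sigma_{15}\gamma^{-1}$ is $T'=\zeta+aP'$, where $P'$ projects onto $\langle sf_2,sf_4\rangle$. The matrix of inner products between the two orthonormal pairs is
$$\frac1d\begin{pmatrix}-1&-c\\-c&1\end{pmatrix},$$
which is $d^{-1/2}$ times an orthogonal matrix. Hence $PP'P=P/d$ and $P'PP'=P'/d$. As $a^2=-d$, we get
$$T_1T'T_1-T'T_1T'=(\zeta^2a+\zeta a^2+a^3/d)(P-P')=a(\zeta^2+\zeta a-1)(P-P')=0 .$$

For (1), write $T_1[\gamma]=Us$ with $U=T_1[(123)]$. The map $U$ multiplies $f_0$ by $\zeta$ and $f_4$ by $\bar\zeta$. It permutes $f_1,f_2,f_3$ cyclically, with multipliers $\zeta,\zeta,\bar\zeta$. Put
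$$m(x)=(2\zeta+\bar\zeta)x^2+(\zeta^2+2)x+3\zeta .$$
Expanding in powers of $x^{-1}$ gives
$$h\big(r,(x-U)^{-1}Ur\big)=\frac{(d-2)\zeta}{x-\zeta}+\frac{(d-1)\bar\zeta}{x-\bar\zeta}+\frac{m(x)}{x^3-\zeta}.$$
Since $s-1$ has rank one,
$$\det(x-Us)=\det(x-U)\Big(1+\tfrac1d\,h\big(r,(x-U)^{-1}Ur\big)\Big)=(x^3-\zeta)(x^2-1)+\tfrac1d\,b(x),$$
where
$$b(x)=(x-\zeta)(x-\bar\zeta)\,m(x)-(x^3-\zeta)\big((2\zeta+\bar\zeta)x-3\big)=d\,(x^3+\zeta x^2).$$
The characteristic polynomial is thus $x^5+\zeta$, and so $(T_1[\gamma])^5=-T_4$. Because $\gamma$ is odd, this is (1). ∎

When $d=1$ the matrices are complex. Up to scalars, the $T_k$ are then reflections of order six of the Eisenstein lattice used in [1]. As soon as $d>1$, the group leaves complex hyperbolic space.

**Proposition 2.** *If $1<d<2$, the image of $\rho_\zeta$ is Zariski dense.*

*Proof.* A subgroup of $Sp(4,1)$ which is not Zariski dense either fixes a point at infinity of $B$ or preserves a proper totally geodesic subspace. We exclude both.

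Identify $B$ with a ball in $\mathbb H^4$ by $w_k=x_kx_0^{-1}$, and write $w_k=u_k+v_kj$ with $u_k,v_k\in\mathbb C$. The map $T_k$ multiplies $u_k$ by $\bar\zeta^2$, multiplies $v_l$ by $\zeta^2$ for $l\ne k$, and fixes the other coordinates. Since $\zeta^2$ is not real, the eight coordinate planes are nontrivial, irreducible and pairwise non-isomorphic real representations of $\langle T_1,\dots,T_4\rangle$. In particular, the origin is the only fixed point of this group in the closed ball.

Let $\Sigma$ be a nonempty invariant totally geodesic subspace. Its point nearest to the origin is fixed by the $T_k$, so it is the origin. The tangent space $T_0\Sigma$ is then a sum of coordinate planes, and it is stable under $S_4$. It contains the direction from $0$ to $s(0)$, which is $(1,1,1,cj)$. As $c\neq0$, it contains a $u$-plane and a $v$-plane, and hence all eight planes. So $\Sigma=B$. ∎

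From now on $\zeta=e^{4\pi i/5}$ and $\rho=\rho_\zeta$. Then $T_k^5=1$, so $\rho$ factors through $G_5$. Call its image $\Pi$. With $\tau=(1+\sqrt5)/2$ we have
$$\zeta+\bar\zeta=-\tau,\qquad d=3-\tau,\qquad c=\tau-1,\qquad h=\mathrm{diag}(1-\tau,1,1,1,1).$$

**Proposition 3.** *The group $\Pi$ lies in a cocompact arithmetic lattice $\Gamma$.*

*Proof.* The matrices have entries in $Q=\mathbb Q(\zeta)+\mathbb Q(\zeta)j$, a totally definite quaternion algebra over $\mathbb Q(\sqrt5)$.

By Libgober's theorem ([14]; see also [2, §7]), $G$ is a quotient of the Artin group of type $E_6$, with the standard generators going to meridians. The image $T$ of any meridian satisfies $T^2+\tau T+1=0$. As for any Hecke algebra, it follows that the $\mathbb Z[\tau]$-span of $\Pi$ is generated by the images of reduced words, one for each element of the finite group $W(E_6)$. Hence $\Pi$ preserves a $\mathbb Z[\tau]$-lattice in $Q^5$.

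Let $\Gamma$ be the stabilizer of this lattice in the unitary group of $h$. The Galois conjugate of $h$ is $\mathrm{diag}(\tau,1,1,1,1)$, which is definite. By [5], $\Gamma$ is a cocompact lattice in $Sp(4,1)$. ∎

## 3. Boundary points

To apply the theory of harmonic maps we need a compact source. Define the *local group* at a point of $\overline M$ to be the orbifold fundamental group of the locus of smooth surfaces in a small neighborhood of the point. We claim that every local group has finite image in $G_5$.

At a stable surface, the local group has a subgroup of finite index generated by commuting meridians, so the claim is clear.

The cusp represents the surface $z_0z_1z_2=z_3^3$, which has three $A_2$ singularities. Its automorphism group is an extension of $S_3$ by a two-dimensional torus. A slice to its orbit is
$$z_0z_1z_2=z_3^3+\sum_{i=0}^2(a_iz_i^2z_3+b_iz_i^3),$$
in which the discriminant is locally the union of the discriminants of the three polynomials $z^3+a_iz+b_i$; see [3, §1]. So a subgroup of finite index in the local group is a quotient of the product of three copies of the three-strand braid group, whose standard generators go to meridians. The quotient of that braid group by the fifth power of a generator has order $600$ [9]. This proves the claim.

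Choose a torsion-free normal subgroup $\Gamma'$ of finite index in $\Gamma$, and put
$$N=\Gamma'\backslash B,\qquad \Pi'=\Pi\cap\Gamma',\qquad \Phi=\Pi/\Pi' .$$
Let $X$ be the normalization of $\overline M$ in the finite cover defined by $G\to\Phi$. It is a normal projective variety with $X/\Phi=\overline M$. The image of a local group is finite, so it meets $\Pi'$ trivially. The cover defined by $G\to\Pi$ therefore extends to an unramified $\Pi'$-cover $\widehat X\to X$, on which all of $\Pi$ acts. Let $Y\to X$ be a $\Phi$-equivariant projective resolution, and let $\widehat Y\to Y$ be the induced cover.

## 4. Construction of a period mapping

Since $\Pi'$ is Zariski dense, there is a unique $\Pi'$-equivariant harmonic map $\hat f:\widehat Y\to B$ [8]. By uniqueness it is $\Pi$-equivariant. It descends to a $\Phi$-equivariant map $f:Y\to N$.

We use the following theorem of Carlson and Toledo ([6, §§6–7]; see also [4, Chapter 6]). A nonconstant harmonic map $f$ from a compact Kähler manifold to a quaternionic hyperbolic manifold is pluriharmonic, and one of the following holds.

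- (a) Its image is a closed geodesic.
- (b) It factors as $\psi\circ\varphi$, where $\varphi$ is a holomorphic map with connected fibers onto a compact Riemann surface $C$.
- (c) It lifts to a horizontal holomorphic map into the twistor space.

First note that $f$ is constant on each fiber of $Y\to X$. Indeed, such a fiber is compact and connected, and it lifts to $\widehat Y$. The composite of $\hat f$ with the squared distance from any point of $B$ is plurisubharmonic, so it is constant on the lift.

Zariski density excludes (a). Suppose that (b) holds. Since $\psi$ is not constant, $\varphi$ contracts every connected subvariety on which $f$ is constant. This applies to the fibers of $Y\to X$, and to the $\Phi$-translates of the fibers of $\varphi$. So $\varphi$ descends to $X$ and is equivariant for an action of $\Phi$ on $C$. We obtain a nonconstant morphism $\overline M\to C/\Phi$. This is impossible, because any two hypersurfaces in $\mathbb P(1,2,3,4,5)$ meet.

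Thus (c) holds. The lift is unique: a point of the twistor fiber is a complex structure on the tangent space of $B$, and it is determined by its value on one nonzero vector in the image of $d\hat f$. So the lift is $\Pi$-equivariant. Being horizontal, it is constant on the fibers of $\widehat Y\to\widehat X$. By normality it descends to a holomorphic map $\widehat X\to Z$. Composing with $\widetilde M_5\to\widehat X$ gives the horizontal map $F$. Dividing by $\Pi$ gives its extension $\overline M\to\Gamma\backslash Z$.

## 5. Properties of the period mapping

It remains to show that $F$ is an immersion and that its extension is finite.

**The Hodge bundles.** Let $L\subset V$ be the tautological line bundle on $Z$, let $L^\perp$ be its orthogonal for $\omega$, and put $E=L^\perp/L$. This is a symplectic bundle of rank eight, and $V/L^\perp=L^{-1}$. The bundles pull back to $\Phi$-equivariant bundles on the projective variety $X$, and hence to algebraic bundles on $M_5$. There the flag $L\subset L^\perp\subset V$ is a complex variation of Hodge structure with Hodge numbers $(1,8,1)$, polarized by $h_0$.

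Let $\mathcal T_\ell$ be the tangent bundle of $M_\ell$. The derivative of $F$ is a map
$$\theta:\mathcal T_5\otimes L\longrightarrow E .$$
Differentiating $\omega(v,\partial_av)=0$ gives
$$\omega(\partial_bv,\partial_av)+\omega(v,\partial_a\partial_bv)=0 .$$
The first term is skew in $a,b$ and the second is symmetric, so both vanish. Hence the image of $\theta$ is isotropic, and $\theta$ and its transpose form a complex
$$0\longrightarrow \mathcal T_5\otimes L\xrightarrow{\ \theta\ }E\xrightarrow{\ \theta^t\ }(\mathcal T_5\otimes L)^\vee\longrightarrow0 .\tag{2}$$
The ranks are $4,8,4$, so (2) is exact precisely where $F$ is an immersion.

We need two standard consequences of Griffiths' curvature formulas [12]. The curvature of $L$ is a positive multiple of $|\theta|^2$. A holomorphic subbundle of $E$ annihilated by $\theta^t$ has seminegative curvature.

A power of $L$ descends from $X$ to $\overline M$, whose Picard group is $\mathbb Z$. Since $F$ is not constant, $L$ has positive degree on some curve, and so it is ample on $X$. As $L$ is pulled back from $\Gamma'\backslash Z$, the map $X\to\Gamma'\backslash Z$ contracts no curve. This proves the finiteness. It also shows that $\theta$ is generically injective.

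**Chern classes of the moduli space.** The orbifolds $M_\ell$ all have the same rational cohomology. Let $H$ be the class coming from $\mathcal O_{\mathbb P^{19}}(1)$. We say that a divisor or bundle has *degree* $k$ if its first Chern class is $kH$. A general complete intersection curve or surface in $\overline M$ misses the cusp. So degrees can be computed on complete curves, and a nonzero effective cycle of codimension two has a nonzero class.

**Lemma.** *For every $\ell$,*
$$c_1(\mathcal T_\ell)=\Big(\frac{32}{\ell}-12\Big)H,\qquad 2\,\mathrm{ch}_2(\mathcal T_\ell)=\Big(16-\frac{256}{\ell^2}\Big)H^2 .$$

*Proof.* Let $\nu$ be the normalization map of $D_\ell$, and let $\mathcal N_\ell$ be its normal bundle. There is an exact sequence
$$0\to\mathcal T_\ell(-\log D_\ell)\to\mathcal T_\ell\to\nu_*\mathcal N_\ell\to0 .$$
The first term is pulled back from $M_1$, so its Chern character does not depend on $\ell$. For the last term,
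$$\mathrm{ch}_1=[D_\ell]=\frac{32H}{\ell},\qquad 2\,\mathrm{ch}_2=\nu_*c_1(\mathcal N_\ell)=\frac q{\ell^2},$$
where $q=\nu_*c_1(\mathcal N_1)$. Since $M_1$ is a quotient of an open set of $\mathbb P^{19}$ by $PGL_4$, we have $c_1(\mathcal T_1)=20H$. The first formula follows.

For the second we use the complex hyperbolic structure: $M_6$ is a ball quotient, and $D_6$ is the image of a union of hyperplanes [2], [3]. If $\lambda$ is the class of the tautological line bundle of the ball, then
$$\mathrm{ch}(\mathcal T_6)=5e^{-\lambda}-1,\qquad c_1(\mathcal N_6)=-\nu^*\lambda .$$
The first formula gives $\lambda=\frac43H$. Hence
$$2\,\mathrm{ch}_2(\mathcal T_6)=\tfrac{80}9H^2,\qquad \tfrac1{36}\,q=-\lambda\,[D_6]=-\tfrac{64}9H^2 .$$
So $q=-256H^2$, and the logarithmic term contributes $(\frac{80}9+\frac{64}9)H^2=16H^2$. ∎

**Immersion in codimension one.** A prime divisor of $M_5$ is either $D_5$, of degree $32/5$, or the zero locus of an invariant, whose degree is a multiple of $4$ and at least $8$. Therefore a nonzero effective divisor has degree at least $32/5$. Moreover every line bundle has a rational section, since the generic stabilizer is trivial. So its degree lies in $\frac45\mathbb Z$.

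Let $S\subset E$ be the saturation of the image of $\theta$, and let $R$ be the effective divisor of zeros of $\wedge^4\theta$. The sheaf $S$ is annihilated by $\theta^t$, and it is a subbundle along a general complete curve. Thus
$$0\ \ge\ \deg S=-\tfrac{28}5+4\deg L+\deg R .$$
Since $\deg L>0$, this gives $\deg R<28/5$, and so $R=0$. It also gives $\deg L\le7/5$. The only positive multiple of $4/5$ in that range is $4/5$, so
$$c_1(L)=\tfrac45H .\tag{3}$$

**Immersion everywhere.** Let $W$ be the locus where (2) is not exact. We have shown that it has codimension at least two. Suppose that it is not empty.

Localize (2), in an étale chart, at the generic point of a component of $W$. We get a complex of free modules of length two over a regular local ring of dimension $k\ge2$, with homology of finite length. By the acyclicity lemma [15], it is a resolution of the cokernel of $\theta^t$. This cokernel is nonzero of finite length, so it has projective dimension $k$. Hence $k=2$.

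It follows that $\mathrm{ch}_2$ of the complex (2), namely
$$2\,\mathrm{ch}_2(\mathcal T_5\otimes L)-\mathrm{ch}_2(E),$$
is the class of a cycle in which every component of $W$ has positive multiplicity. In particular it is not zero.

On the other hand, $V$ is flat, so $\mathrm{ch}_2(E)=-c_1(L)^2$. By the Lemma and (3), the class equals
$$2\,\mathrm{ch}_2(\mathcal T_5)+2c_1(\mathcal T_5)\,c_1(L)+5c_1(L)^2=\Big(\frac{144}{25}-\frac{224}{25}+\frac{80}{25}\Big)H^2=0 .$$
This contradiction shows that $W$ is empty, and the theorem is proved. ∎

## 6. The corollaries

For (1), an isotropy group of $\widetilde M_5$ acts effectively on its chart and leaves the immersion $F$ invariant, so it is trivial. The curvature of $L$ is now a Kähler form. Up to a constant, its metric is the one induced from $B$ by the composite $\widetilde M_5\to Z\to B$. This composite is thus an isometric immersion, and it is minimal because it is pluriharmonic. The group $G_5$ is infinite by Proposition 2.

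For (2), take $f:Y\to N$ as in Section 4. Its horizontal lift is generically an immersion, so $f$ has rank eight. The group $f_*\pi_1(Y)=\Pi'$ is Zariski dense. The tautological quaternionic line bundle on $N$, viewed as a complex bundle $\mathcal Q$ of rank two, pulls back to $L\oplus\bar L$. Since $L$ is ample on $X$,
$$\int_Yf^*c_2(\mathcal Q)^2=\int_Yc_1(L)^4>0 ,$$
and so $f_*[Y]\ne0$.

For (3), take the image of $X$ in $\Gamma'\backslash Z$. The map from $X$ factors through the normalization of this image, so the monodromy of the normalization contains $\Pi'$. Four is the maximal dimension because the tangent spaces of a horizontal subvariety are isotropic in a symplectic space of dimension eight.
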